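\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\sA}{{\mathsf A}}
\newcommand{\sI}{{\mathsf I}}
\newcommand{\sP}{{\mathsf P}}
\newcommand{\sQ}{{\mathsf Q}}
\newcommand{\sR}{{\mathsf R}}
\newcommand{\sS}{{\mathsf S}}
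\newcommand{\sT}{{\mathsf T}}
\newcommand{\sY}{{\mathsf Y}}
\newcommand{\se}{{\mathsf e}}
\newcommand{\sh}{{\mathsf h}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\aj}{\mathrm{aj}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\la}{\lambda}
\newcommand{\pt}{\bullet}

\begin{document}
\title[The $\slt$ relations on the universal Jacobian]
{The $\slt$ relations on the universal Jacobian are the Faber--Zagier--Pixton relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every genus Yin's $\slt$ relations on the universal Jacobian
give exactly the Faber--Zagier relations on $\cM_g$ and Pixton's relations on
all powers of the universal curve. We realize the $\slt$ action by the heat
equation and express both systems of relations as the cancellation of poles.
It follows that Yin's conjecture for the universal Jacobian is equivalent to
Pixton's conjecture for the symmetric powers of the universal pointed curve.
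\end{abstract}
\maketitle

\section{Introduction}
\subsection{Relations on the moduli spaces of smooth curves}
Fix $g\ge2$. Let $\pi:\cC_g\to\cM_g$ be the universal smooth curve of genus $g$
and $K$ its relative canonical class. Set $\kappa_k=\pi_*K^{k+1}$, so that
$\kappa_{-1}=0$ and $\kappa_0=2g-2$. Chow rings have rational coefficients.
The basic problem about the tautological ring of $\cM_g$ is to find the
relations among the classes $\kappa_k$, see \cite{F}.

The standard relations are written with the series
\begin{equation}\label{AB}
A(T)=\sum_{k\ge0}\frac{(6k)!}{(3k)!(2k)!}\Bigl(\frac T{576}\Bigr)^k,\qquad
B(T)=\sum_{k\ge0}\frac{(6k)!}{(3k)!(2k)!}\,\frac{6k+1}{6k-1}\Bigl(\frac T{576}\Bigr)^k.
\end{equation}
Put $H_0=A$, $H_1=B$, $\{\sum c_kT^k\}_\kappa=\sum c_k\kappa_kT^k$ and
\[
\Psi(T)=(1+q_3T+q_6T^2+\cdots)A(T)+(q_1+q_4T+q_7T^2+\cdots)B(T).
\]
For $a_1,\dots,a_n\in\{0,1\}$, the coefficient of $T^r\prod_jq_j^{\rho_j}$ in
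\begin{equation}\label{FZ}
\exp\bigl(-\{\log\Psi\}_\kappa\bigr)\prod_{i=1}^n\frac{H_{a_i}(\psi_iT)}{\Psi(\psi_iT)}
\end{equation}
vanishes on $\cM_{g,n}$ provided that
\begin{equation}\label{FZcond}
3r-g-1-\sum_jj\rho_j-\sum_ia_i\in2\Z_{\ge0}.
\end{equation}
For $n=0$ these are the Faber--Zagier relations, proved by Pandharipande and
Pixton \cite{PP}. For $n>0$ they are the restrictions of Pixton's relations
\cite{Pi}, proved in cohomology in \cite{PPZ} and in the Chow ring by Janda
\cite{J1}. (The denominators in \eqref{FZ} replace $\kappa_k$ by
$\kappa_k+\sum_i\psi_i^k$.) Pixton's relations on the fibre powers $\cC_g^n$
are recalled in Section \ref{SYSTEMS}.

\subsection{The universal Jacobian and its $\slt$ relations}
Polishchuk \cite{Po1,Po2} obtained relations on a Jacobian from the action of
$\slt$ on its Chow ring. Yin \cite{Y1,Y2} carried this over to the universal
Jacobian $\cJ\to\cM_{g,1}$.

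Let $\sT$ be the polynomial ring over $\Q$ in $\psi$ and in the variables
\[
p_{i,j},\qquad 0\le i\le j+2,\quad j\ge0,\quad i\equiv j\ (\mathrm{mod}\ 2),\quad (i,j)\ne(0,0).
\]
We set $p_{0,0}=g$, and $p_{i,j}=0$ for all other indices. The variable
$p_{i,j}$ has {\it weight} $i$, {\it level} $j$ and {\it degree} $(i+j)/2$. The
variable $\psi$ has weight $0$, level $2$ and degree $1$. Define
\begin{equation}\label{D}
\cD=\frac12\sum_{i,j,k,l}\Bigl(\psi\,p_{i-1,j-1}p_{k-1,l-1}
-\binom{i+k-2}{i-1}p_{i+k-2,j+l}\Bigr)\frac{\partial^2}{\partial p_{i,j}\partial p_{k,l}}
+\sum_{i,j}p_{i-2,j}\frac{\partial}{\partial p_{i,j}}.
\end{equation}
This operator preserves the level, lowers the weight by $2$, and is linear over
the subring of weight $0$.

On the universal curve over $\cJ$, let $x_0$ be the class of the marked section
and $\ell$ the first Chern class of the Poincar\'e bundle, trivialized along
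this section.

\begin{theorem}[Yin \cite{Y2}]\label{YIN}
Map $\sT$ to $\CH(\cJ)$ by sending $\psi$ to the cotangent class at the marked
point and
\[
p_{i,i+2k-2}\mapsto\frac1{i!}\,\pi_*\Bigl(\ell^i\Bigl(\frac{K+2x_0+\psi}2\Bigr)^k\Bigr).
\]
The image is the tautological ring of $\cJ$, and the map intertwines $\cD$ with
the lowering operator of $\slt$.
\end{theorem}

Pull-back under multiplication by $d$ on $\cJ$ acts on classes of weight $i$ by
$d^i$. Such classes vanish for $i>2g$ by \cite{DM}. Therefore the elements
\begin{equation}\label{SL2REL}
\cD^\nu\alpha\qquad(\nu\ge0,\ \ \alpha\in\sT\text{ of weight}>2g)
\end{equation}
vanish on $\cJ$. We call them the {\it $\slt$ relations} and denote by
$\sY\subset\sT$ the ideal they generate. They include the generators with
$j>2g-2$, because $p_{j+2-2k,j}=\cD^kp_{j+2,j}$. Yin conjectured that the
$\slt$ relations account for all tautological relations on $\cJ$.

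The relations of weight $0$ live on $\cM_{g,1}$ and can be pushed forward to
$\cM_g$. Yin computed with them and proved that the tautological ring is
Gorenstein for $\cM_{g,1}$ with $g\le19$ and for $\cM_g$ with $g\le23$. In genus
$24$, and as far as the computations went, he recovered the Faber--Zagier
relations \cite{Y1,Y2}. This left open whether the two systems agree in every
genus. Drummond-Cole and Tavakol \cite{DT} derived one family of Faber--Zagier
relations from the Jacobian, and raised the problem of obtaining further
relations of Faber, Zagier and Pixton on $\cC_g^n$ in this way.

We prove that the two systems agree, on $\cM_g$ and on every $\cC_g^n$
(Theorem \ref{MAIN} and Corollary \ref{COR}). We do not use the validity of
Pixton's relations. Hence we also obtain a proof of them in $\CH(\cC_g^n)$ which
involves no virtual classes.

We do not prove that either system contains all relations. For Pixton's original
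system, a counterexample with very large genus and very many markings has been
announced in \cite{O}. What we show is that the question of completeness on
$\cJ$ is the same as the one on symmetric powers (Theorem \ref{EQUIV}).

\subsection{Functional realization of the $\slt$ action}
Linear forms in the variables $p_{i,j}$ can be labeled by polynomials
$S(X,\hbar)$. Let $\cD$ act on the exponentials of these linear forms. For
$\psi=0$ it moves $S$ in such a way that $e^{-S/\hbar}$ solves the heat
equation. The terms with $\psi$ add a second heat equation. As a result,
$\exp(\tau\cD)$ is a composition of two formal Gaussian integrals, and the
$\slt$ relations say that it has no pole, after normalization, at $\tau=\infty$.

We expand around $S=X^3/3$. Then two critical points collide at $\tau=\infty$,
and the first integral is of Airy type. Undoing the second integral gives the
product formula (Proposition \ref{PRODUCT}), which ties the generating series of
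the $\slt$ relations to that of Pixton's relations. A triangularity argument
shows that their polar parts generate the same ideal.

Several of these ideas are taken from earlier work. The Airy origin of $A$ and
$B$ is explained in \cite{BJP}; see also \cite{I,PPZ}. Reading tautological
relations off poles along a discriminant, and comparing them by a reduction to
the $A_2$ singularity, is the method used by Janda \cite{J2} for cohomological
field theories. Lemma \ref{NORMAL} is a formal version of the normal form of
Chester, Friedman and Ursell \cite{CFU}. The passage from $S$ to $e^{-S/\hbar}$
is the Hopf--Cole transformation.

Section \ref{FORMAL} introduces the formal tautological rings and states the
results. In Section \ref{PIXTON} we collect Pixton's relations into one series
and define its analog on $\cJ$. In Section \ref{HEAT} we compute
$\exp(\tau\cD)$ and prove the product formula. Section \ref{COMPARE} compares
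the two ideals on $\cJ$, and Section \ref{ABEL} transfers the result to
$\cC_g^n$.

\section{Formal tautological rings and the main theorem}\label{FORMAL}
To compare two systems of relations, we need rings in which neither of them has
been imposed. We describe these rings and then give the precise statements.

\subsection{The rings $\sS_N$ and $\sT_N$}
For a finite set $N$, let $\sS_N$ be the algebra over
$\Q[\kappa_1,\kappa_2,\dots]$ with generators $K_i$ and
$\Delta_{ij}=\Delta_{ji}$ of degree $1$ and relations
\begin{equation}\label{DIAG}
\Delta_{ij}(K_i-K_j)=\Delta_{ij}(\Delta_{ik}-\Delta_{jk})=\Delta_{ij}(\Delta_{ij}+K_i)=0.
\end{equation}
Here $i,j,k\in N$ are distinct. This ring maps to $\CH(\cC_g^N)$.

Define two $\Q[\psi]$-linear maps from $\Q[\psi][X,\hbar]$ to $\sT$ by
\begin{equation}\label{BRACKETS}
\Bigl\langle X^i\Bigl(\frac{\hbar+\psi}2\Bigr)^k\Bigr\rangle=i!\,p_{i,i+2k-2},\qquad
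[H]=\langle H\rangle-\frac{H(0,\psi)-H(0,-\psi)}{\psi}.
\end{equation}
Since $x_0\ell=0$, $x_0K=\psi x_0$ and $x_0^2=-\psi x_0$, the images of
$\langle H\rangle$ and $[H]$ in $\CH(\cJ)$ are $\pi_*H(\ell,K+2x_0)$ and
$\pi_*H(\ell,K)$. We have
\[
\langle1\rangle=\langle X\rangle=[1]=[X]=0,\qquad[\hbar]=2g-2,\qquad
\langle X^2\rangle=[X^2]=2p_{2,0}.
\]
The elements $[X^i\hbar^k]$ other than $[1],[X],[\hbar]$ are free generators of
$\sT$ over $\Q[\psi]$. We identify the subring of weight $0$ with $\sS_{\{0\}}$
by $K_0=\psi$ and $\kappa_k=[\hbar^{k+1}]$.

For $N\ni0$, let $\sT_N$ be the $\sT$-algebra with generators
$K_i,\ell_i,\Delta_{ij}$ of degree $1$, subject to \eqref{DIAG} and
\[
\Delta_{ij}(\ell_i-\ell_j)=0,\qquad K_0=\psi,\qquad\ell_0=0.
\]
Thus $\sT_{\{0\}}=\sT$, and there is a natural map $\sS_N\to\sT_N$. We write
$\sR_N$ for either $\sS_N$ or $\sT_N$. In the first case all terms containing a
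class $\ell_i$ are to be omitted.

\subsection{Push-forwards and Abel--Jacobi maps}
We denote an additional point by $\pt$.

\begin{lemma}\label{PUSH}
The $\sR_N$-module $\sR_{N\cup\pt}$ is generated by the elements
$\ell_\pt^iK_\pt^k$ and $\Delta_{j\pt}$. There is a unique $\sR_N$-linear map
$\pi_*:\sR_{N\cup\pt}\to\sR_N$ such that
\[
\pi_*K_\pt^k=\kappa_{k-1},\qquad\pi_*(\ell_\pt^iK_\pt^k)=[X^i\hbar^k],\qquad\pi_*\Delta_{j\pt}=1.
\]
Push-forwards along different points commute.
\end{lemma}
\begin{proof}
This is standard; we include the argument. The first claim follows from the
relations. They also show that $\sR_N$ is spanned over the ground ring by the
products $\prod_{J\in\omega}\Delta_J\ell_J^{i_J}K_J^{k_J}$. Here $\omega$ is a
set partition of $N$ and $\Delta_J$ is the small diagonal of the block $J$. In
$\sT_N$ we take $i_J=k_J=0$ for the block containing $0$.

Let $\rho_\omega$ be the homomorphism to a polynomial ring which identifies the
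$K_i$, and the $\ell_i$, within each block, and sends $\Delta_{ij}$ to $-K_i$ if
$i,j$ lie in one block and to $0$ otherwise. It is injective on the span of the
products attached to $\omega$, and kills those attached to partitions that do
not refine $\omega$. So the $\rho_\omega$ are jointly injective.

Suppose $\sum a_{ik}\ell_\pt^iK_\pt^k+\sum b_j\Delta_{j\pt}=0$. Taking $\pt$ as a
separate block gives $\rho_\omega(a_{ik})=0$. Adjoining $\pt$ to a block $J$ then
gives $\rho_\omega(\sum_{j\in J}b_j)=0$. Hence $a_{ik}=0$ and $\sum b_j=0$, so
$\pi_*$ is well defined. For two points $a,b$, the two orders of push-forward
agree on the products of a class at $a$ with a class at $b$ or with
$\Delta_{ab}$, and these products generate the module.
\end{proof}

For $\sigma\in\sR_{N\cup\pt}$ and $j\in N$ we put
$\sigma|_j=\pi_*(\Delta_{j\pt}\sigma)$. Then
$\Delta_{j\pt}\sigma=\Delta_{j\pt}\,\sigma|_j$.

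Let $N=\{0,1,\dots,n\}$ and $m\in\Z^n$. Set
\begin{equation}\label{PI}
\Pi_{i\pt}=\Delta_{i\pt}-\Delta_{0\pt}-\Delta_{0i}-K_0,\qquad
L_m=\sum_{i=1}^nm_i\Pi_{i\pt}.
\end{equation}
We have $\Delta_{0\pt}L_m=0$ and $\pi_*L_m=0$. The class $L_m$ is the pull-back
of $\ell$ under the Abel--Jacobi map $\cC_g^N\to\cJ$ given by the divisor
$\sum m_i(x_i-x_0)$. Accordingly, we define a homomorphism
\[
\aj_m^*:\sT\to\sS_N,\qquad\psi\mapsto K_0,\quad[H]\mapsto\pi_*H(L_m,K_\pt).
\]
By $\ell_\pt\mapsto L_m$ it extends to the rings with additional points, and it
commutes with push-forward along those points.

If $\alpha$ has weight $n$, then $\aj_m^*\alpha$ is a homogeneous polynomial of
degree $n$ in $m$. We denote its coefficient of $m_1\cdots m_n$ by
$\alpha^\flat$. This element is invariant under the permutations of
$1,\dots,n$.

\subsection{Pixton's relations on $\cC_g^N$}\label{SYSTEMS}
Define power series $C_k(T)$ by
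\[
C_1=\frac BA,\qquad C_{k+1}=\frac12\Bigl(3-2k-3T\frac d{dT}\Bigr)C_k .
\]
For $M\subset N$, let $R_{M,r}\in\sS_N$ be the component of degree $r$ of
\begin{equation}\label{BASIC}
\exp\bigl(-\{\log A\}_\kappa\bigr)\big|_{T=1}\cdot
\sum_\omega\prod_{J\in\omega}\Delta_J\,C_{|J|}(K_J),
\end{equation}
where $\omega$ runs over the set partitions of $M$.

\begin{definition}
The {\it Pixton ideals} $\sP_N\subset\sS_N$ form the smallest family of ideals
which is stable under push-forward and contains the elements $R_{M,r}$ with
$3r-g-1-|M|\in2\Z_{\ge0}$.
\end{definition}

Up to normalization, this is the form of Pixton's relations given in \cite{J1},
restricted to $\cC_g^N$. Proposition \ref{OPEN} below verifies that it reduces
to \eqref{FZ} away from the diagonals.

\subsection{The main theorem}
\begin{theorem}\label{MAIN}
Let $g\ge2$, $n\ge0$ and $N=\{0,1,\dots,n\}$.
\begin{enumerate}
\item[(i)] The ideal $\sP_N$ is generated by the sets $\aj_m^*\sY$, $m\in\Z^n$.
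\item[(ii)] An element $\alpha\in\sT$ of weight $n$ belongs to $\sY$ if and only
if $\alpha^\flat\in\sP_N$.
\end{enumerate}
\end{theorem}

The proof has three steps. We first show that $\sP_N$ is generated by certain
polar coefficients of one series (Proposition \ref{GEN}). The same series makes
sense over $\sT$, where it defines an ideal $\sQ(\sT)$. The main step is the
equality $\sY=\sQ(\sT)$ (Theorem \ref{YQ}). Both parts are deduced from it in
Section \ref{ABEL}.

\begin{corollary}\label{COR}
The $\slt$ relations of weight $0$ span the ideal generated by Pixton's relations
\eqref{FZ} on $\cM_{g,1}$. Their push-forwards span the ideal generated by the
Faber--Zagier relations on $\cM_g$.
\end{corollary}
\begin{proof}
For $n=0$ the map $\aj^*$ is the projection to weight $0$. The relations of
weight $0$ span an ideal, since $\cD$ is linear over $\sS_{\{0\}}$. By Theorem
\ref{MAIN} it is $\sP_{\{0\}}$. The Pixton ideals are stable under pull-back by
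Proposition \ref{GEN}, and $\pi_*(K_0\beta)=(2g-2)\beta$ for
$\beta\in\sS_\emptyset$. Hence $\pi_*\sP_{\{0\}}=\sP_\emptyset$. It remains to
apply Proposition \ref{OPEN}.
\end{proof}

\begin{theorem}\label{EQUIV}
For each $g\ge2$ the following statements are equivalent.
\begin{enumerate}
\item[(a)] The kernel of $\sT\to\CH(\cJ)$ is $\sY$.
\item[(b)] For all $n\ge0$, every $S_n$-invariant element of
$\sS_{\{0,\dots,n\}}$ which vanishes in the Chow ring belongs to the Pixton ideal.
\item[(c)] Statement {\rm(b)} holds for $n\le2g$.
\end{enumerate}
\end{theorem}

\section{The generating series of Pixton's relations}\label{PIXTON}
Here we rewrite the inequality and the parity condition in Pixton's relations as
one condition on the poles of a series.

\subsection{Regular series}
Let $\la$ be a variable and put
\[
\zeta=\la^2,\qquad\partial_\zeta=\frac1{2\la}\partial_\la .
\]
We also use auxiliary formal variables, called parameters. By a {\it series} over
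a graded ring $\sR$ we mean a formal sum in which, for each degree $d$ and each
monomial in the parameters, the coefficient lies in $\sR^d[\la^{\pm1}]$. The
series is {\it plain} if all these coefficients lie in $\sR^d[\zeta]$. We write
$\fm^k$ for the formal sums whose terms all have degree at least $k$ in the
parameters.

Let $\sI\subset\sR$ be a homogeneous ideal. A series is {\it regular} modulo
$\sI$ if the coefficients of all negative powers of $\la$ lie in $\sI$. It is
{\it evenly regular} if this holds for the even negative powers.

Even regularity is preserved by multiplication by a plain series, by
$\partial_\zeta$, and by the substitution of plain series from $\fm$ for the
parameters. In all substitutions below, each coefficient of the result is a
finite sum.

\subsection{The Airy series}
Let ${\mathbb E}[G]=\exp(\frac{\hbar}{4\la}\partial_y^2)G(y)|_{y=0}$ be the formal
Gaussian mean with variance $\hbar/2\la$. For a Laurent polynomial $\phi(z)$ define
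\[
\cE(\phi)={\mathbb E}\bigl[e^{-y^3/3\hbar}\phi(\la+y)\bigr]\in\Q[\la^{\pm1}][[\hbar]],\qquad
\cI(\phi)=(2\la)^{-1/2}e^{2\la^3/3\hbar}\,\cE(\phi).
\]
Here $\phi(\la+y)$ is expanded in powers of $y$. Thus $\cI(\phi)$ is the Laplace
expansion of $(2\pi\hbar)^{-1/2}\int\phi(z)e^{(\zeta z-z^3/3)/\hbar}dz$ at $z=\la$.
Note that $\cE(\phi)\equiv\phi(\la)$ modulo $\hbar$.

\begin{lemma}\label{AIRY}
We have
\begin{equation}\label{PARTS}
\cE(z^2\phi)=\zeta\,\cE(\phi)+\hbar\,\cE(\phi'),\qquad
\hbar\partial_\zeta\cI(\phi)=\cI(z\phi).
\end{equation}
With $T=\hbar/\la^3$ we have $\cE(1)=A(T)$, $\cE(z)=-\la B(T)$ and
\begin{equation}\label{WR}
A(T)B(-T)+A(-T)B(T)=-2.
\end{equation}
\end{lemma}
\begin{proof}
The first identity is the rule $2\la\,{\mathbb E}[yG]=\hbar\,{\mathbb E}[G']$,
because $z^2-\zeta=2\la y+y^2$. If $G$ does not depend on $\la$, applying
$\hbar\partial_\la$ to $(2\la)^{-1/2}{\mathbb E}[G]$ replaces $G$ by $-y^2G$. So
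$\hbar\partial_\la\cI(\phi)$ is obtained by inserting
$(2\la^2-y^2)\phi+\hbar\phi'$ in place of $\phi$. By the first identity we may
insert $2\la z\phi$ instead. This proves the second identity.

The Gaussian moments give $\cE(1)=A$. The second identity then gives
$\cE(z)=\la(A-\frac14TA-\frac32T^2A')$. This equals $-\la B$, since the ratio of
the $k$-th coefficient of $A$ to the preceding one is $(6k-1)(6k-5)/48k$.
Finally, $\cI(1)$ and its image under $\hbar\mapsto-\hbar$ both solve
$\hbar^2\partial_\zeta^2U=\zeta U$. Their Wronskian does not depend on $\zeta$,
which is \eqref{WR}.
\end{proof}

Set $\sA=\cI(1)$ and
\[
F(\zeta,\hbar)=-\hbar\log\sA=-\tfrac23\la^3+\tfrac\hbar2\log2\la-\hbar\log A(\hbar/\la^3).
\]
Primes on functions of $\zeta$ denote $\partial_\zeta$, and shifts of $\zeta$ are
understood as Taylor expansions. By Lemma \ref{AIRY},
\begin{gather}
F^{(k)}=\la^{3-2k}C_k(\hbar/\la^3)\quad(k\ge1),\qquad (F')^2-\hbar F''=\zeta,\label{RIC}\\
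(\hbar\partial_\zeta)^k\sA=(a_k+b_kF')\,\sA,\qquad a_k,b_k\in\Q[\zeta,\hbar].\label{LATTICE}
\end{gather}

\subsection{The series $\Omega(\sigma)$}
A series $\sigma$ over $\sR_{N\cup\pt}$ is called {\it admissible} if it is plain
and lies in $\fm$. In the case of $\sT_N$ we allow an additional summand
$c\,\ell_\pt$ with $c\in\Q$. For admissible $\sigma$ define
\begin{equation}\label{OMEGA}
\Omega(\sigma)=\exp\pi_*F(\zeta+\sigma,K_\pt).
\end{equation}
The logarithm in $F$ contributes the factor $(2\la)^{g-1}$. Since
$\pi_*1=\pi_*\ell_\pt=0$, every other term of the exponent has positive degree or
lies in $\fm$. So $\Omega(\sigma)$ is a series over $\sR_N$.

Consider the universal element, with parameters $s_{ik}$ and $\mu_j$,
\[
\sigma_N=\sum_{i,k\ge0}s_{ik}\,\ell_\pt^iK_\pt^k+\sum_{j\in N}\mu_j\Delta_{j\pt}.
\]
Let $\sQ(\sR_N)$ be the smallest homogeneous ideal modulo which
$\Omega(\sigma_N)$ is evenly regular. The generators of $\sQ(\sT)$ are homogeneous
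for the weight as well.

\begin{lemma}\label{ANY}
For every admissible $\sigma$, the series $\Omega(\sigma)$ is evenly regular
modulo $\sQ(\sR_N)$.
\end{lemma}
\begin{proof}
If $c=0$, or if $c$ is treated as a parameter, then by Lemma \ref{PUSH} the series
is obtained from $\Omega(\sigma_N)$ by a substitution. In a fixed degree, the
coefficient of a monomial in the other parameters is a polynomial in $c$.
Therefore $c$ can be specialized.
\end{proof}

\begin{lemma}\label{POINT}
Let $j\in N$ and let $\mu$ be a new parameter. There are plain series $a,b$ over
$\sR_N$ such that
\[
\Omega(\sigma+\mu\Delta_{j\pt})=\bigl(a+b\,F'(\zeta+\sigma|_j,K_j)\bigr)\,\Omega(\sigma).
\]
\end{lemma}
\begin{proof}
We have $\Delta_{j\pt}^k=(-K_j)^{k-1}\Delta_{j\pt}$. Put $\xi=\zeta+\sigma|_j$ and
$\hbar=K_j$. Then the exponent in \eqref{OMEGA} increases by
$-\hbar^{-1}(F(\xi-\mu\hbar,\hbar)-F(\xi,\hbar))$. Hence
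\begin{equation}\label{LEG}
\frac{\Omega(\sigma+\mu\Delta_{j\pt})}{\Omega(\sigma)}
=\sum_{k\ge0}\frac{(-\mu)^k}{k!}\,\frac{(\hbar\partial_\zeta)^k\sA}{\sA}(\xi,K_j),
\end{equation}
and we apply \eqref{LATTICE}.
\end{proof}

\begin{proposition}\label{GEN}
The ideals $\sQ(\sR_N)$ are stable under pull-back and push-forward, and
$\sQ(\sS_N)$ maps into $\sQ(\sT_N)$. Moreover, $\sQ(\sS_N)=\sP_N$.
\end{proposition}
\begin{proof}
The assertions on pull-backs and on the map $\sS_N\to\sT_N$ follow by setting some
of the parameters to zero.

Let $j\notin N$ and let $\beta\in\sR_{N\cup j}$ be homogeneous. By Lemma \ref{POINT},
\[
\beta\,\Omega(\sigma_{N\cup j})=\bigl(a+b\,F'(\zeta+\sigma_N|_j,K_j)\bigr)\Omega(\sigma_N)
\]
with plain $a,b$. Rename $j$ as $\pt$ and push forward. The first summand gives
$(\pi_*a)\,\Omega(\sigma_N)$. The second gives the coefficient of a new parameter
$\nu$ in $\Omega(\sigma_N+\nu b)$. Both are evenly regular modulo $\sQ(\sR_N)$.
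This proves stability under push-forward.

By \eqref{RIC}, the coefficient of $\prod_{j\in M}\mu_j$ in $\Omega(\sigma_N)$ is
\begin{equation}\label{MULTI}
(2\la)^{g-1}\sum_r\la^{|M|-3r}R_{M,r}.
\end{equation}
The exponent $g-1+|M|-3r$ is even and negative exactly when
$3r-g-1-|M|\in2\Z_{\ge0}$. Thus $\sP_N\subset\sQ(\sS_N)$.

Conversely, take $\beta_1,\dots,\beta_k\in\sS_{N\cup\pt}$ and a set $M$ of $k$ new
points. Place $\beta_i$ at the $i$-th point, multiply the product of these classes
by \eqref{MULTI}, and push forward along $M$. The result is the coefficient of
$\nu_1\cdots\nu_k$ in $\Omega(\sum\nu_i\beta_i)$. Every coefficient of
$\Omega(\sigma_N)$ is of this form up to a scalar. Thus $\sQ(\sS_N)\subset\sP_N$.
\end{proof}

\subsection{Restriction to $\cM_{g,n}$}
For $N=\emptyset$ the next statement is essentially the comparison of relations
made in \cite{PP}.

\begin{proposition}\label{OPEN}
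Set $\Delta_{ij}=0$ and $K_i=\psi_i$. Then the image of $\sP_N$ is the ideal
generated by the relations \eqref{FZ}, \eqref{FZcond}.
\end{proposition}
\begin{proof}
Let $\Lambda$ be the ring of power series in the parameters with coefficients in
$\Q[\zeta,\hbar]$, and put $\mathcal L=\Lambda\sA+\Lambda\hbar\sA'$. For
$U=a\sA+b\hbar\sA'$ with $a-1,b\in\Lambda\cap\fm$, consider the series
\begin{equation}\label{UV}
\exp\bigl(-\pi_*(K_\pt\log U(\zeta,K_\pt))\bigr)\prod_{i\in N}\frac{V_i}{U}(\zeta,\psi_i),
\qquad V_i\in\mathcal L.
\end{equation}
Let $\sI(U)$ be the smallest homogeneous ideal modulo which all of them are evenly
regular. It is enough to take the $V_i$ from a generating set of $\mathcal L$.
Dividing $U$ by $a$ multiplies \eqref{UV} by an invertible plain series. So
$\sI(U)$ depends only on $b/a=\sum_kc_k\hbar^k$.

Let $\sI$ be the ideal obtained when the $c_k$ are independent parameters. By
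substitution, $\sI(U)\subset\sI$. Equality holds if the $c_k$ are congruent modulo
$\fm^2$, up to sign, to distinct parameters, because then the substitution can be
inverted.

First take $a=1+\sum_{k\ge1}q_{3k}\hbar^k$, $b=-\sum_{k\ge0}q_{3k+1}\hbar^k$ and
$V_i=(-\hbar\partial_\zeta)^{a_i}\sA$. Up to a constant, \eqref{UV} becomes
$\la^{g-1+\sum a_i}$ times \eqref{FZ}, with $T=\la^{-3}$ and with $\la^jq_j$ in
place of $q_j$. The even negative powers of $\la$ correspond to \eqref{FZcond}.
Hence the relations \eqref{FZ} generate $\sI$.

Next consider $\Omega(\sigma_N)$. The parameter $s_{00}$ only shifts $\zeta$, so we
may set it to zero. Take $U=\sA(\zeta+\sum_{k\ge1}s_{0k}\hbar^k,\hbar)$. By
\eqref{LATTICE} it has the required form, with $c_k\equiv s_{0,k+1}$. By
\eqref{LEG}, modulo the diagonals the coefficients of $\Omega(\sigma_N)$ in the
$\mu_i$ are, up to scalars, the series \eqref{UV} with
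$V_i=(\hbar\partial_\zeta)^{k_i}U$. These elements generate $\mathcal L$. Hence the
image of $\sP_N$ is $\sI$ as well.
\end{proof}

\section{Functional realization and the product formula}\label{HEAT}
We now turn to the $\slt$ relations. We express them as polar coefficients, solve
the flow of $\cD$, and connect the answer with the series of Section \ref{PIXTON}.

\subsection{The $\slt$ relations as poles}
Let $\se$ be the multiplication by $p_{2,0}$, and let $\sh$ act on weight $i$ by
$i-g$. From \eqref{D} we get $[\se,\cD]=\sh$. Define
\[
\cG(\epsilon)=\exp(-\se/\epsilon)\,\epsilon^{-\sh}\exp(\cD/\epsilon).
\]
This operator preserves the level. If $\alpha$ has weight $i$, the component of
weight $i'$ of $\cG(\epsilon)\alpha$ is $\epsilon^{g-(i+i')/2}$ times an element
of $\sT$. Differentiating, we find
\begin{equation}\label{ODE}
\cG'(\epsilon)=\exp(-\se/\epsilon)\,\epsilon^{-\sh}
\Bigl(\se-\frac\sh\epsilon-\frac\cD{\epsilon^2}\Bigr)\exp(\cD/\epsilon)
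=\cG(\epsilon)\,\se .
\end{equation}

A {\it potential} is a power series $W\in\fm$ in the parameters with coefficients
in $\Q[z,\hbar]$. To a potential we attach the following series over $\sT$, written
in the variable $z$ instead of $\la$:
\begin{equation}\label{PHI}
\Phi_W(z)=\cG(2z)\exp\bigl\langle X^3/3+W(X+z,\hbar)\bigr\rangle .
\end{equation}
It is well defined because $\langle X^3\rangle$ has positive level.

\begin{lemma}\label{POLES}
Let $\sI\subset\sT$ be an ideal which is homogeneous for the weight and the level.
Then $\sY\subset\sI$ if and only if $\Phi_W$ is regular modulo $\sI$ for every
potential $W$.
\end{lemma}
\begin{proof}
If $\alpha$ has weight $>2g$, then all coefficients of $\cG(\epsilon)\alpha$ lie in
$\sY$. For arbitrary $\alpha$, \eqref{ODE} gives
$\partial_\epsilon^{g+1}\cG(\epsilon)\alpha=\cG(\epsilon)\se^{g+1}\alpha$. Hence
$\cG(\epsilon)\alpha$ has no pole modulo $\sY$. The coefficients of the exponential
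in \eqref{PHI} are polynomials in $z$, so $\Phi_W$ is regular modulo $\sY$.

For the converse, take $W=\sum t_{ik}z^i\hbar^k$. A linear substitution of the
$t_{ik}$ with coefficients in $\Q[z]$ turns $W(X+z,\hbar)$ into $W(X,\hbar)$, and
it preserves regularity. Extract the coefficient of a monomial in the $t_{ik}$ and
then the component of lowest level. We find that $\cG(\epsilon)\alpha$ has no pole
modulo $\sI$ whenever $\alpha$ is a product of elements $\langle X^i\hbar^k\rangle$.
By $\Q[\psi]$-linearity this holds for all $\alpha$.

If $\alpha$ has weight $>2g$, then $\cG(\epsilon)\alpha$ contains only negative
powers of $\epsilon$, so it vanishes modulo $\sI$. Multiplying by
$\exp(\se/\epsilon)$, we obtain $\cD^\nu\alpha\in\sI$ for all $\nu$.
\end{proof}

\subsection{The heat equation}
In this subsection primes denote $\partial_X$.

\begin{lemma}\label{DEXP}
Let $H\in\fm$ have coefficients in $\Q[X,\hbar]$. Then
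\[
\cD e^{\langle H\rangle}=\Bigl(\frac12\bigl\langle(\hbar+\psi)H''-(H')^2\bigr\rangle
+\frac\psi2\langle H'\rangle^2+H'(0,-\psi)\langle H'\rangle\Bigr)e^{\langle H\rangle}.
\]
\end{lemma}
\begin{proof}
Expand $H$ in the monomials $\frac1{i!}X^i(\frac{\hbar+\psi}2)^k$. The coefficient
of the monomial $X$ is $H'(0,-\psi)$. If it is zero, the formula is a restatement
of \eqref{D}. In general we apply this case to $H-H'(0,-\psi)X$ and use
$\langle1\rangle=\langle X\rangle=0$.
\end{proof}

Let $S\in\fm$ have coefficients in $\Q[X,\hbar]$. Define
\[
u_\tau(X,\hbar)=\exp\Bigl(\frac{\tau\hbar}2\partial_X^2\Bigr)e^{-S/\hbar},\qquad
S_\tau=-\hbar\log u_\tau .
\]
Then
\begin{equation}\label{HJ}
\partial_\tau S_\tau=\tfrac12\bigl(\hbar S_\tau''-(S_\tau')^2\bigr).
\end{equation}
In particular, $S_\tau$ contains no negative powers of $\hbar$.

\begin{proposition}\label{FLOW}
Let $a$ be a new variable. After inverting $\psi$, we have
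\[
u_\tau(a,-\psi)\,e^{\langle S_\tau(X+a,\hbar)\rangle}
=\exp\Bigl(-\frac{\tau\psi}2\partial_a^2\Bigr)
\Bigl(e^{S(a,-\psi)/\psi}\,\exp(\tau\cD)\,e^{\langle S(X+a,\hbar)\rangle}\Bigr).
\]
\end{proposition}
\begin{proof}
Write $w$ and $G$ for the two factors on the left. By Lemma \ref{DEXP} and \eqref{HJ},
\[
\cD G=\partial_\tau G+\tfrac\psi2\,\partial_a^2G+S_\tau'(a,-\psi)\,\partial_aG .
\]
We also have $\psi\,\partial_aw=S'_\tau(a,-\psi)\,w$ and
$\partial_\tau w+\frac\psi2\partial_a^2w=0$. Therefore
\[
\cD(wG)=\bigl(\partial_\tau+\tfrac\psi2\partial_a^2\bigr)(wG).
\]
The right hand side of the proposition satisfies the same equation, and the two
sides agree at $\tau=0$.
\end{proof}

We will apply this with
\begin{equation}\label{CUBIC}
S=X^3/3+W(X+\la,\hbar),\qquad\tau=1/2\la .
\end{equation}
To justify it, put a parameter $v$ in front of $X^3$. Extend the level grading by
giving $X,a$ level $1$ and $\hbar$ level $2$. All our operators preserve the level,
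while $X^3/\hbar$ and $\langle X^3\rangle$ have level $1$. For a fixed monomial in
the other parameters, each level thus contains only finitely many powers of $v$,
and we may set $v=1$.

\subsection{The product formula}
For a potential $W$, put
\begin{gather*}
F_W=-\hbar\log\cI(e^{-W/\hbar}),\qquad
\Omega_W=\exp\pi_*F_W(\zeta+\ell_\pt,K_\pt)=\exp\,[F_W(\zeta+X,\hbar)],\\
\cE_\pm(\phi)=\cE(\phi\,e^{-W/\hbar})\big|_{\hbar=\pm\psi},\qquad
\cN(\chi,\phi)=\frac1{2\la}\,\cE_+(\chi)\,\cE_-(\phi).
\end{gather*}
We extend $\cN$ linearly to series $\phi(z)$ over $\sT$.

\begin{proposition}\label{PRODUCT}
We have
\[
\Omega_W=\cN(1,\Phi_W),\qquad-F_W'(\zeta,\psi)\,\Omega_W=\cN(z,\Phi_W).
\]
\end{proposition}
\begin{proof}
Take $S$ and $\tau$ as in \eqref{CUBIC}. The translation rule for Gaussian means is
\[
\exp\Bigl(\frac\hbar{4\la}\partial_X^2\Bigr)G(X)
=e^{-\la X^2/\hbar}\,{\mathbb E}\bigl[G(y)e^{2\la Xy/\hbar}\bigr],
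\]
an identity of power series in $X$. By \eqref{PARTS}, multiplying $\phi$ by
$e^{\xi z/\hbar}$ shifts $\zeta$ by $\xi$ in $\cI(\phi)$. Since $y=z-\la$, we obtain
\begin{equation}\label{STAU}
S_\tau=\la X^2+2\la^2X+\tfrac23\la^3-\tfrac\hbar2\log2\la+F_W(\zeta+2\la X,\hbar).
\end{equation}
In particular $F_W$ has no negative powers of $\hbar$, so $\Omega_W$ is defined.

Set $a=0$ in Proposition \ref{FLOW} and apply $\exp(-\se/2\la)(2\la)^{-\sh}$ to both
sides. By \eqref{BRACKETS}, the left hand side before this operation is
\[
\exp\bigl([S_\tau]+S_\tau(0,\psi)/\psi\bigr)=\exp\,[S_\tau]\,/\,\cE_+(1).
\]
By \eqref{STAU},
\[
[S_\tau]=2\la\,p_{2,0}-(g-1)\log2\la+[F_W(\zeta+2\la X,\hbar)].
\]
The operator $(2\la)^{-\sh}$ is $(2\la)^g$ times the ring automorphism which
replaces $X$ by $X/2\la$ inside the brackets. So the left hand side becomes
$2\la\,\Omega_W/\cE_+(1)$.

On the right hand side we have
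\[
\langle S(X+a,\hbar)\rangle=2a\,p_{2,0}+\langle X^3/3+W(X+\la+a,\hbar)\rangle .
\]
By \eqref{ODE}, $\cG(2\la)\exp(2a\se)=\cG(2\la+2a)$. So the right hand side becomes
\[
\exp\Bigl(-\frac\psi{4\la}\partial_a^2\Bigr)
\Bigl(e^{(a^3/3+W(\la+a,-\psi))/\psi}\,\Phi_W(\la+a)\Bigr)\Big|_{a=0}=\cE_-(\Phi_W).
\]
This proves the first formula. The second follows from it, because
$\cE_+(z)=-F_W'(\zeta,\psi)\,\cE_+(1)$ by \eqref{PARTS}.
\end{proof}

\begin{remark}
Here is the first nontrivial term for $W=0$. We have
$\langle X^3/3\rangle=2p_{3,1}$ and $p_{0,2}=\kappa_1/4+g\psi$. A direct computation
with \eqref{D} gives $\cD^3p_{3,1}^2=6g(g-2)\psi-\frac52\kappa_1$. So in weight $0$
\[
\Phi_0=(2z)^g\Bigl(1+\frac{12g(g-2)\psi-5\kappa_1}{48z^3}+\cdots\Bigr),\qquad
\cE(z^g)=\la^g\Bigl(1+\frac{12g(g-2)+5}{48\la^3}\hbar+\cdots\Bigr).
\]
The class $\psi$ cancels in $\cN(1,\Phi_0)$. What remains is
$(2\la)^{g-1}(1-\frac5{48}\kappa_1\la^{-3}+\cdots)$, the beginning of the
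Faber--Zagier series.
\end{remark}

\section{Comparison of the two ideals on the Jacobian}\label{COMPARE}
Our goal here is the equality $\sY=\sQ(\sT)$. We show that the product formula
turns regularity into even regularity, and then bring $\Omega_W$ to the form
\eqref{OMEGA}.

\subsection{Regularity and even regularity}
\begin{lemma}\label{KERNEL}
For $i,k\in\Z$, the series $\cN(z^i,z^k)$ has no negative powers of $\psi$, and it
is congruent to $\frac12\la^{i+k-1}$ modulo $\psi$ and $\fm$. If $i,k\ge0$, it has
no even negative powers of $\la$.
\end{lemma}
\begin{proof}
With the notation \eqref{CUBIC},
\[
\cE_+(1)\,\cE_-(1)=\exp\frac{S_\tau(0,-\psi)-S_\tau(0,\psi)}\psi .
\]
The ratio $\cE(\phi e^{-W/\hbar})/\cE(e^{-W/\hbar})$ is the derivative of
$S_\tau(0,\hbar)$ with respect to $S$ in the direction $\phi(\la+X)$. By \eqref{HJ},
neither expression has negative powers of $\psi$ or $\hbar$. The congruence follows
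from $\cE(\phi)\equiv\phi(\la)$ modulo $\hbar$.

Let $i,k\ge0$ and $T=\psi/\la^3$. By Lemma \ref{AIRY}, the coefficient of any monomial
in the parameters is a combination, over $\Q[\zeta,\psi^{\pm1}]$, of
\[
\la^{-1}A(T)A(-T),\qquad\la B(T)B(-T),\qquad A(T)B(-T),\qquad B(T)A(-T).
\]
The first two series are odd in $\la$. The even part of each of the last two is $-1$
by \eqref{WR}.
\end{proof}

\begin{lemma}\label{TRACE}
Let $\sI\subset\sT$ be a homogeneous ideal. A series $\Phi(z)$ is regular modulo
$\sI$ if and only if $\cN(1,\Phi)$ and $\cN(z,\Phi)$ are evenly regular modulo $\sI$.
\end{lemma}
\begin{proof}
By Lemma \ref{KERNEL} we may work over $\sT/\sI$, and the nonnegative powers of $z$
in $\Phi$ give evenly regular series. So we may assume that $\Phi$ contains only
negative powers of $z$.

Suppose $\Phi\ne0$. Among its nonzero components, choose one for which the sum of
the degree in $\sT$ and the degree in the parameters is minimal. It is a Laurent
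polynomial $\phi(z)$. The corresponding components of $\cN(1,\Phi)$ and $\cN(z,\Phi)$
are $\phi(\la)/2\la$ and $\phi(\la)/2$. At least one of them contains an even
negative power of $\la$.
\end{proof}

Lemmas \ref{POLES} and \ref{TRACE} together with Proposition \ref{PRODUCT} yield

\begin{proposition}\label{CRIT}
Let $\sI\subset\sT$ be an ideal which is homogeneous for the weight and the level.
Then $\sY\subset\sI$ if and only if $\Omega_W$ and $F_W'(\zeta,\psi)\Omega_W$ are
evenly regular modulo $\sI$ for every potential $W$.
\end{proposition}

\subsection{The normal form}
As before, $\Lambda$ is the ring of power series in the parameters with coefficients
in $\Q[\zeta,\hbar]$.

\begin{lemma}\label{NORMAL}
For every potential $W$ there are $\gamma,\eta\in\Lambda\cap\fm$ such that
\begin{equation}\label{CFU}
F_W(\zeta,\hbar)=\gamma(\zeta,\hbar)+F\bigl(\zeta+\eta(\zeta,\hbar),\hbar\bigr).
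\end{equation}
Every pair $\gamma,\eta\in\Lambda\cap\fm$ arises in this way.
\end{lemma}
\begin{proof}
Let $\widehat W=W(\hbar\partial_\zeta,\hbar)$. By \eqref{PARTS},
$\cI(e^{-W/\hbar})=\exp(-\widehat W/\hbar)\,\sA$. For $\gamma,\eta\in\Lambda\cap\fm$ put
$U=e^{-\gamma/\hbar}\sA(\zeta+\eta,\hbar)$ and $f=F'(\zeta+\eta,\hbar)$. By \eqref{RIC},
\[
\hbar\partial_\zeta U=-\bigl(\gamma'+(1+\eta')f\bigr)U,\qquad
\hbar\partial_\zeta(fU)=-\bigl((1+\eta')(\zeta+\eta)+\gamma'f\bigr)U.
\]
Iterating, we get $\widehat WU=(\alpha+\beta f)U$. Here $\alpha,\beta\in\Lambda$ are
linear in $W$, and for each monomial of $W$ they are polynomials in $\zeta,\hbar,\eta$
and the derivatives of $\gamma,\eta$.

Introduce a variable $s$ and consider the system
\[
\partial_s\gamma=\alpha,\qquad\partial_s\eta=\beta,\qquad\gamma|_{s=0}=\eta|_{s=0}=0.
\]
Since $W\in\fm$, it can be solved by induction on the degree in the parameters, and
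the coefficients of the solution are polynomials in $s$. For this solution
$\partial_sU=-\widehat WU/\hbar$. Hence $U=\exp(-s\widehat W/\hbar)\,\sA$, and $s=1$
gives \eqref{CFU}.

Suppose we add to $W$ a term $\delta W\in\fm^d$. Modulo $\fm^{d+1}$, the pair
$(\gamma,\eta)$ changes by the image of $\delta W$ under the $\Q[\hbar]$-linear map
\[
\Q[z,\hbar]\to\Q[\zeta,\hbar]^2,\qquad z^k\mapsto(a_k,b_k),
\]
with $a_k,b_k$ from \eqref{LATTICE}. Order the monomials of the target as
$(1,0),(0,1),(\zeta,0),(0,\zeta),\dots$. The images of $z^{2k}$ and $z^{2k+1}$ have
highest terms $(\zeta^k,0)$ and $(0,-\zeta^k)$. So this map is bijective, and the
last assertion follows by successive approximation.
\end{proof}

\subsection{The equality of ideals}
\begin{theorem}\label{YQ}
We have $\sY=\sQ(\sT)$.
\end{theorem}
\begin{proof}
Let $W$ be a potential, $\mu$ a new parameter and $\xi=\ell_\pt+\mu\Delta_{0\pt}$. By
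Lemma \ref{NORMAL},
\begin{equation}\label{BOTH}
\exp\pi_*F_W(\zeta+\xi,K_\pt)
=\exp\bigl(\pi_*\gamma(\zeta+\xi,K_\pt)\bigr)\cdot\Omega\bigl(\xi+\eta(\zeta+\xi,K_\pt)\bigr).
\end{equation}
The first factor on the right is an invertible plain series. So by Lemma \ref{ANY},
\eqref{BOTH} is evenly regular modulo $\sQ(\sT)$. Its coefficients of $\mu^0$ and
$\mu^1$ are $\Omega_W$ and $F_W'(\zeta,\psi)\Omega_W$. Proposition \ref{CRIT} gives
$\sY\subset\sQ(\sT)$.

For the opposite inclusion we work modulo $\sY$. By Lemma \ref{NORMAL} we can choose
$W$ such that $\gamma=0$ and $\eta=\sum s_{ik}\zeta^i\hbar^k$. Put
$\sigma=\ell_\pt+\eta(\zeta+\ell_\pt,K_\pt)$. Then
\[
\Omega_W=\Omega(\sigma),\qquad
F_W'(\zeta,\psi)=\bigl(1+\eta'(\zeta,\psi)\bigr)F'(\zeta+\sigma|_0,\psi).
\]
By Proposition \ref{CRIT}, both $\Omega(\sigma)$ and $F'(\zeta+\sigma|_0,\psi)\Omega(\sigma)$
are evenly regular. By Lemma \ref{POINT}, so is $\Omega(\sigma+\mu_0\Delta_{0\pt})$.

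The substitution $s_{ik}\mapsto\sum_{j\ge i}\binom ji(-\zeta)^{j-i}s_{jk}$ transforms this
series into $\Omega(\ell_\pt+\sigma_{\{0\}})$. The ideal $\sY$ is homogeneous for the
weight. Rescaling $\ell_\pt$ and the $s_{ik}$, we conclude that
$\Omega(c\,\ell_\pt+\sigma_{\{0\}})$ is evenly regular for every rational $c\ne0$. Each of
its coefficients is a polynomial in $c$, so the same holds for $c=0$. Thus
$\sQ(\sT)\subset\sY$.
\end{proof}

\section{From the Jacobian to the powers of the curve}\label{ABEL}
It remains to derive Theorems \ref{MAIN} and \ref{EQUIV}. Throughout this section
$N=\{0,1,\dots,n\}$.

\subsection{Proof of Theorem \ref{MAIN}}
(i) Let $\sI\subset\sS_N$ be the ideal generated by the sets $\aj_m^*\sY$. We have
$\aj_m^*\Omega(\sigma_{\{0\}})=\Omega(\aj_m^*\sigma_{\{0\}})$. Theorem \ref{YQ},
Lemma \ref{ANY} and Proposition \ref{GEN} therefore give $\sI\subset\sP_N$.

Now treat $m_1,\dots,m_n$ as parameters. For $\alpha\in\sY$, the polynomial
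$\aj_m^*\alpha$ takes values in $\sI$ at all integer points, so its coefficients lie in
$\sI$. Apply $\aj_m^*$ to $\Omega(\ell_\pt+\mu\Delta_{0\pt}+\sum_ks_{0k}K_\pt^k)$. It
follows that
\[
\Omega\Bigl(L_m+\mu\Delta_{0\pt}+\sum_ks_{0k}K_\pt^k\Bigr)
\]
is evenly regular modulo $\sI$. By \eqref{PI}, the substitution
\[
m_i\mapsto\mu_i,\qquad\mu\mapsto\sum_{i=0}^n\mu_i,\qquad
s_{00}\mapsto s_{00}+\sum_{i=1}^n\mu_i(\Delta_{0i}+K_0)
\]
transforms this series into $\Omega(\sigma_N)$. Hence $\sP_N\subset\sI$.

(ii) If $\alpha\in\sY$, then $\alpha^\flat\in\sP_N$ by (i). For the converse, given
$\beta\in\sS_N$, let $\beta^\sharp\in\sT$ be the push-forward of
$\ell_1\cdots\ell_n\beta\in\sT_N$ along the points $1,\dots,n$. We claim that
\begin{equation}\label{SHARP}
(\alpha^\flat)^\sharp=n!\,\alpha
\end{equation}
for $\alpha$ of weight $n$. It is enough to take $\alpha=\prod_r[X^{i_r}\hbar^{k_r}]$. Then
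\[
\alpha^\flat=\sum\prod_ri_r!\;\pi_*\Bigl(K_\pt^{k_r}\prod_{i\in J_r}\Pi_{i\pt}\Bigr),
\]
where the sum is over the decompositions $\{1,\dots,n\}=\bigsqcup_rJ_r$ with $|J_r|=i_r$.
Since $[X]=0$ and $\ell_0=0$, the push-forward of $\ell_i\Pi_{i\pt}$ along the point $i$ is
$\ell_\pt$. This gives \eqref{SHARP}.

If $\alpha^\flat\in\sP_N$, then $(\alpha^\flat)^\sharp\in\sQ(\sT)$ by Proposition
\ref{GEN}. So $\alpha\in\sY$ by Theorem \ref{YQ}.\qed

\subsection{Proof of Theorem \ref{EQUIV}}
Clearly (b) implies (c). Assume (c), and let $\alpha\in\sT$ vanish on $\cJ$. Different
weights belong to different eigenspaces in $\CH(\cJ)$, so we may assume that $\alpha$ has
weight $n$. If $n>2g$, then $\alpha\in\sY$ by definition. Otherwise, $\alpha^\flat$ is
$S_n$-invariant and vanishes in the Chow ring. Hence $\alpha^\flat\in\sP_N$, and
$\alpha\in\sY$ by Theorem \ref{MAIN}. This proves (a).

Assume (a). We prove (b) by induction on $n$. For $\beta\in\sS_N$ and $1\le i\le n$, let
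$\beta^{(i)}$ be obtained from $\beta$ by renaming $i$ as $\pt$. Define
\[
\Pi_i\beta=\pi_*(\Pi_{i\pt}\,\beta^{(i)}).
\]
The operators $\Pi_i$ preserve $\sP_N$ by Proposition \ref{GEN}.

Let $\beta$ be $S_n$-invariant and vanish in the Chow ring. By \eqref{PI},
\[
\beta-\Pi_i\beta=\pi_*(\Delta_{0\pt}\beta^{(i)})+(\Delta_{0i}+K_0)\,\pi_*\beta^{(i)}.
\]
The two push-forwards are $S_{n-1}$-invariant elements of $\sS_{N\setminus i}$ which vanish
in the Chow ring. By induction, $\beta\equiv\Pi_i\beta$ modulo $\sP_N$ for each $i$, and
consequently $\beta\equiv\Pi_1\cdots\Pi_n\beta$. For $n=0$ this congruence is trivial.

The element $\beta^\sharp$ has weight $n$ and vanishes on $\cJ$, so it lies in $\sY$. The
map $\aj_m^*$ commutes with push-forward and replaces $\ell$ by $L_m$ at each of the $n$
points. Taking the coefficient of $m_1\cdots m_n$ and using the symmetry of $\beta$, we get
\[
(\beta^\sharp)^\flat=n!\,\Pi_1\cdots\Pi_n\beta .
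\]
The left hand side lies in $\sP_N$ by Theorem \ref{MAIN}. Therefore $\beta\in\sP_N$.\qed

\end{document}
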